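# Non-uniqueness of complete Ricci flows, and the sharp curvature threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge5$ we construct a smooth complete metric from which uncountably many smooth complete Ricci flows start. For $n\ge 6$ the initial metric is a Riemannian product, and one of the flows loses this product structure immediately. All these flows satisfy $|\mathrm{Rm}|\le c/t^2$. Conversely, uniqueness and the preservation of product and Kähler structures hold in every dimension when $|\mathrm{Rm}|\le Ct^{-\gamma}$ with $\gamma<2$.

## 1. Introduction

A *complete Ricci flow* is a solution of $\partial_tg=-2\,\mathrm{Ric}$ on a connected manifold $M$ that is smooth on $M\times[0,T]$, with $g(t)$ complete for every $t$, including $t=0$. Is such a flow determined by $g(0)$? If $g(0)$ is a product, does it at least remain one?

Uniqueness is known in the following cases.

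* For bounded curvature, by Chen–Zhu [CZ]; see also Kotschwar [K2].
* Under the bound $|\mathrm{Rm}|\le C/t$, by Lee [L].
* On surfaces, with no further hypothesis, by Topping [T1].
* For a short time, with no hypothesis on the flow, when $g(0)$ has Ricci curvature bounded below and positive injectivity radius. This is due to Huang–Peng [HP], following Chen's work [Ch] in dimensions two and three.

Cook [Co] proved that products are preserved when $|\mathrm{Rm}|\le\epsilon(n)/t$. Huang–Tam [HT] proved a similar result for Kähler structures. The examples of non-uniqueness known to me, such as [AK, T2], start from singular or incomplete data, or change the underlying manifold.

We show that the answer to both questions is no.

**Theorem A.** *Let $n\ge5$ and $c_*>0$. There are a smooth complete metric $g_0$ on $M^5=\mathbb R^3\times S^2$ and a time $T>0$ with the following properties. Consider the complete Ricci flows on $(M^5\times\mathbb R^{n-5})\times[0,T]$ satisfying*
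$$g(0)=g_0\oplus g_{\rm eucl},\qquad |\mathrm{Rm}|\le c_*/t^2 .$$

1. *There is a continuum of distinct such flows.*
2. *If $n\ge6$, there is such a flow for which no $g(t)$ with $t>0$ is the product of a metric on $M^5$ and a metric on $\mathbb R^{n-5}$.*

The exponent $2$ is optimal.

**Theorem B.** *Let $\mathcal K:(0,T]\to(0,\infty)$ be continuous and nonincreasing, with $\int_0^T\sqrt{\mathcal K}\,dt<\infty$. Consider complete Ricci flows of any dimension with $|\mathrm{Rm}|\le\mathcal K(t)$.*

1. *Two such flows with the same initial metric coincide.*
2. *Along such a flow, every $g(0)$-parallel tensor extends to a family of $g(t)$-parallel tensors. Product decompositions and Kähler structures of $g(0)$ are preserved.*

Thus, for $n\geq5$, uniqueness holds in the class $|\mathrm{Rm}|\le Ct^{-\gamma}$ exactly when $\gamma<2$. The same is true of the preservation of products for $n\ge6$. We do not decide whether unconditional uniqueness holds in dimensions three and four.

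### The mechanism

Hamilton's cigar soliton of circumference $2\pi\sqrt w$ retracts with speed $2/\sqrt w$. Long thin cigars were used by Giesen–Topping [GT] to produce unbounded curvature. We use cigars with $\sqrt w$ proportional to $t$, warped with a line and a two-sphere. Their tips form a submanifold, the *axis*. Two effects combine.

First, the axis moves so fast that its induced metric is essentially whatever it finds in the initial data along its path. We can therefore prescribe that metric almost freely as a function of time. We arrange that the heat equation on the axis has a bounded solution $\psi\not\equiv0$ with zero initial data. This cannot happen on a complete Ricci flow itself [KP].

Second, the tip reaches each two-sphere just before that sphere would collapse. This makes the position of the tip unstable, and displacements grow like $t^4$.

The displacement $t^4\psi$ then almost solves the linearized flow with zero initial data. It is small enough as $t\to0$ to survive the nonlinear terms. Our linear estimate uses curvature as a barrier, an idea of Anderson–Chow [AC].

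Sections 2–6 prove Theorem A. Section 7 is independent of them and proves Theorem B.

## 2. The data

Write $M=\mathbb R^2\times\mathbb R\times S^2\times\mathbb R^{n-5}$. Use polar coordinates $(r,\theta)$ on $\mathbb R^2$, the coordinate $y$ on $\mathbb R$, and $z$ on $\mathbb R^{n-5}$. Everything will be invariant under $O(2)\times O(3)$. Put
$$\xi=r^2/2,\qquad x=\xi+2t .$$
The axis is $\{\xi=0\}$. Partial derivatives refer to the coordinates $(x,t,y)$ on $\{x\ge2t\ge0\}\times\mathbb R$. A hat denotes restriction to the axis: $\hat F(t,y)=F(2t,t,y)$.

### Scales

Fix smooth functions $\varphi_1,\varphi_2$ on $[0,\infty)$ such that

* $\varphi_1(0)>0$, $0<\varphi_1'\le1$, and $\varphi_1(s)=s$ for $s\ge1$;
* $0\le\varphi_2'\le1$, $\varphi_2(s)=s$ for $s\le3$, and $\varphi_2$ is constant for $s\ge4$.

Let $t_0(y)=10^{-5(1+y^2)}$. Define the following functions of $(x,y)$:
$$\rho=t_0\,\varphi_1(x/t_0),\qquad \varepsilon=\delta\varphi_2(\rho),\qquad w=\varepsilon\rho,\qquad U_0=\tfrac14\sqrt{w\rho/\rho_x}.$$
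Also set
$$U=\xi+U_0,\qquad \ell=\xi+Aw .$$
The constant $A\ge1$ is fixed in Section 5. The constant $\delta>0$ is chosen last and is always assumed small. We have $\rho\ge x$, with equality for $x\ge t_0$, and
$$\varepsilon\le4\delta,\qquad U_0\asymp\varepsilon^{1/2}\rho,\qquad w\le\ell\le U\le C\rho,\qquad w/U\le C\varepsilon^{1/2}.$$

Constants $c,C$ never depend on $\delta$. We write
$$F\lesssim G\quad\text{if}\quad |F|\le C|\log\varepsilon|^C\,G\ \text{ pointwise}.$$
The symbol $o(1)$ means uniformly small as $\delta\to0$.

### Waists

Enumerate the integer pairs $(i,l)$ with $1\le l\le i$ lexicographically by $j=1,2,\dots$, so that $i\le j\le i^2$. Put
$$x_j=10^{-j},\qquad y_j=i-\frac li,\qquad d_j=\frac1{10i},\qquad \Lambda_j=41\log\frac1{\delta x_j},$$
and let $I_j^m=[y_j-md_j,\ y_j+3+md_j]$. Choose cutoff functions with values in $[0,1]$ as follows.

* $\eta_j=1$ on $I^0_j$, with support in $I_j^1$.
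* $\tilde\eta_j=1$ on $I_j^2$, with support in $I_j^3$.
* $\alpha=1$ on $[2,8]$, with support in $(1,9)$.
* $\tilde\alpha=1$ on $[4,6]$, with support in $(3,7)$.

We require the $m$-th derivatives of $\eta_j$ and $\tilde\eta_j$ to be $O(i^m)$. Define
$$v_0(x,y)=81\log\frac1\varepsilon-\sum_j\Lambda_j\Big(\alpha(x/x_j)\,\eta_j(y)+\tilde\alpha(x/x_j)\,\tilde\eta_j(y)\Big).$$
The sum is locally finite in $y$, so $v_0$ is smooth up to $x=0$.

If $x\ge x_j$ and $y\ge i-2$, then $\rho=x$, because $j\le(y+2)^2\le5(1+y^2)$. Call $W_j=[3x_j,7x_j]\times I_j^1$ the $j$-th *waist*. The definitions give three properties.

**(W1)** $e^{-v_0}\le C/\varepsilon$ everywhere, and $e^{-v_0}\le C\varepsilon^{40}$ off the waists.

**(W2)** On the neighbourhood $[2x_j,8x_j]\times I_j^2$ of $W_j$,
$$v_0=81\log\frac1{\delta x}-\Lambda_j\big(\eta_j(y)+\tilde\alpha(x/x_j)\big).$$
In particular, $\rho$ and $\partial_xv_0$ do not depend on $y$ there.

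**(W3)** All derivatives of positive order of $\log\rho$, $\log\varepsilon$, $\log U_0$ and $v_0$ with respect to $\rho\partial_x$ and $\partial_y$ are $\lesssim1$.

For (W3), note that $|y|\le C|\log\varepsilon|$ wherever $\rho$ depends on $y$, and that $i\le C|\log\varepsilon|$ on the support of the $j$-th summand.

## 3. An approximate Ricci flow

### The equations

We seek a metric
$$\bar g=\frac{d\xi^2}{P}+Pe^{-2Q}d\theta^2+e^{2v}dy^2+e^{2\beta}g_{S^2}+dz^2 ,$$
whose coefficients are smooth functions of $(x,t,y)$. It is smooth across the axis if $P=2\xi+O(\xi^2)$ and $\hat Q=0$.

Let $Z=P_x+P(v_x+2\beta_x-Q_x)$. This function will be bounded, and $\hat Z=2$. Hence $(Z-2)\partial_\xi$ is a smooth vector field with a complete flow. We pull everything back by this flow without changing notation. The time derivative on $M$ then becomes
$$\tfrac d{dt}=\partial_t+Z\partial_x .$$
Put
$$\Box=\tfrac d{dt}-\Delta,\qquad E=\tfrac d{dt}\bar g+2\,\mathrm{Ric}(\bar g),\qquad \mathcal H=\partial_t-P\partial_x^2 .$$
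Let $e_1=\sqrt P\,\partial_x$. Let $e_2$ and $e_3$ be the unit vectors in the $\theta$ and $y$ directions, and let $e_4,e_5$ be an orthonormal frame tangent to $S^2$. We identify vectors and covectors.

Suppose for the moment that nothing depends on $y$. Then $Z=\Delta x$, so $\Box=\mathcal H$ on functions of $(x,t)$. Moreover,
$$E=-E_P\,e_1^2+(E_P-2E_Q)\,e_2^2+2E_v\,e_3^2+2E_\beta\,(e_4^2+e_5^2),\tag{3.1}$$
where, with $G=P_xQ_x-P(Q_x^2+v_x^2+2\beta_x^2)$,
$$E_P=\mathcal H\log P-2G,\qquad E_Q=\mathcal HQ-G,\qquad E_v=\mathcal Hv,\qquad E_\beta=\mathcal H\beta+e^{-2\beta}.$$
The last three terms of (3.1) come from the usual warped product formulas. The first follows from Bochner's formula $\Box P=-E(\nabla x,\nabla x)-2|\nabla^2x|^2$, since $P=|\nabla x|^2$ and $\Box x=0$. The Hessian of $x$ has diagonal entries $P_x/2$, $P_x/2-PQ_x$, $Pv_x$, $P\beta_x$, $P\beta_x$.

We call $E_P,E_Q,E_v,E_\beta$ the *residuals*. We make them small by a matched asymptotic expansion, treating $y$ as a parameter.

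### Function classes

Let $\zeta=2\xi/\hat w$. The *layer* is the region $\zeta\le2\log^2\hat\varepsilon$. In it,
$$\zeta\lesssim1,\qquad w/\hat w-1\lesssim\varepsilon,\qquad U\asymp\varepsilon^{-1/2}w .$$
Let $\chi$ be a fixed cutoff function of $\zeta/\log^2\hat\varepsilon$, equal to $1$ on $[0,1]$ and supported in $[0,2)$. Put
$$q=\chi e^{-\zeta},\qquad P_0=w(1-q).$$
For constant $w$, and without the cutoff, $P_0$ describes the cigar soliton.

Define an outer class $\mathcal O^a$ and an inner class $\mathcal I^a$ as follows.

* $F\in\mathcal O^a$ if $F$ and all its iterated derivatives along $U\partial_x$, $\rho(\partial_t+2\partial_x)$, $\partial_y$ are $\lesssim\varepsilon^a$.
* $F\in\mathcal I^a$ if $F$ is supported in the layer, and $F$ and all its iterated derivatives along $w\partial_x$, $\rho(\partial_t+2\partial_x)$, $\partial_y$ are $\lesssim\varepsilon^ae^{-\zeta}$.

Errors caused by $\chi$ carry a factor $e^{-\log^2\hat\varepsilon}$. They therefore lie in every $\mathcal O^a$, and we omit them from formulas. Set
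$$\mathcal S^a=\mathcal O^a+\mathcal I^{a+1/2},\qquad \mathcal R^a=U^{-1}(\mathcal O^a+\mathcal I^a).$$
The following rules are immediate:
$$\begin{gathered}\partial_x\mathcal S^a,\ \partial_t\mathcal S^a,\ w\partial_x^2\mathcal S^a\subset\mathcal R^a,\qquad w\mathcal R^a\subset\mathcal O^{a+1/2}+\mathcal I^{a+1/2},\\ (\mathcal O^a+\mathcal I^a)\,\mathcal R^{a'}\subset\mathcal R^{a+a'}.\end{gathered}\tag{3.2}$$
Elements of $\mathcal R^{1/2}$ are $\lesssim\varepsilon^{1/2}/U\lesssim1/\rho$.

**Proposition 3.1.** *There are $p,Q,v_1,\beta_1\in\mathcal S^{1/2}$, with $\hat p=\hat Q=0$, such that for*
$$P=P_0e^p,\qquad v=v_0+v_1,\qquad\beta=\tfrac12\log U+\beta_1$$
*all four residuals lie in $\mathcal R^{40}$. The values of $p,Q,v_1,\beta_1$ at $(x,t,y)$ depend only on the restrictions of $\rho(\cdot,y)$ and $\partial_xv_0(\cdot,y)$ to an interval about $x$ of length $\lesssim w$.*

*Proof.* Call $(p,Q,v_1,\beta_1)\in(\mathcal S^{1/2})^4$ *admissible* if $\hat p=\hat Q=0$. For admissible data, Taylor expansion at $\xi=0$ gives
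$$\hat E_P=\hat E_Q=-4\,\widehat{Q_x}.\tag{3.3}$$
By (W3) and (3.2), admissible data also satisfy
$$\begin{gathered}v_x,\ \beta_x\in\mathcal R^0,\qquad Q_x,\ wp_{xx},\ wQ_{xx},\ wv_{xx},\ w\beta_{xx}\in\mathcal R^{1/2},\\ P/P_0-1,\ \ P_x-2q\in\mathcal O^{1/2}+\mathcal I^{1/2}.\end{gathered}\tag{3.4}$$
Let $\mathcal H_0=\partial_t-P_0\partial_x^2$ and $J=4q/(\hat w(1-q))$. Direct computation gives
$$\begin{aligned}\mathcal H\log P&=\mathcal H_0\log P_0+(e^p-1)\Big(\frac w{\hat w}J-P_0(\log w)_{xx}\Big)+\mathcal Hp,\\
\mathcal H_0\log P_0&=\frac q{1-q}\Big(\frac{4(w-\hat w)}{\hat w^2}-\zeta\frac{\hat w_t}{\hat w}\Big)-P_0(\log w)_{xx}\ \in\mathcal R^{1/2}.\end{aligned}\tag{3.5}$$
The last large bracket is $\zeta$ times a smooth function of size $1/\rho$, so there is no singularity at the axis. Likewise, if $F\in\mathcal S^a$ and $\hat F=0$, then $JF\in U^{-1}\mathcal I^a$, because $F/\xi$ is an average of $F_x$.

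Since $\partial_t(\frac12\log U)=-1/U$, the zero quadruple has residuals in $\mathcal R^{1/2}$.

Suppose that admissible data have residuals in $\mathcal R^a$, with $a\ge\frac12$. We improve them to $\mathcal R^{a+1/2}$ by correcting $v,\beta,Q,p$ in this order.

Add $F\in\mathcal S^a$ to one unknown, with $\hat F=0$ in the case of $p$. By (3.2), (3.4) and (3.5), its own residual changes, modulo $\mathcal R^{a+1/2}$, by the second column of the table below. The other residuals change by elements of $\mathcal R^{a+1/2}$. The one exception is that changing $Q$ changes $E_P$ by an element of $\mathcal R^a$, which is harmless because $p$ is corrected last.

In the table, $\omega=1-e^{-\zeta}$ and $\mathcal A=\omega\partial_\zeta+1$.

| unknown | change of residual | outer form | inner form |
|---|---|---|---|
| $v$ | $\mathcal H_0F$ | $F_t$ | $\mathcal A\,\partial_\zeta F$ |
| $\beta$ | $\mathcal H_0F-2F/U$ | $U^{-1}(UF)_t$ | $\mathcal A\,\partial_\zeta F$ |
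| $Q$ | $\mathcal H_0F-2qF_x$ | $F_t$ | $\partial_\zeta\mathcal AF$ |
| $p$ | $\mathcal H_0F+JF$ | $F_t$ | $\omega\,\partial_\zeta(\omega^{-1}\mathcal AF)$ |

For $F\in\mathcal O^a$, the change equals the outer form modulo $U^{-1}\mathcal I^a+\mathcal R^{a+1/2}$. For $F\in\mathcal I^{a+1/2}$, it equals $-4/\hat w$ times the inner form modulo $\mathcal R^{a+1/2}$.

*Outer step.* Let $E^o\in U^{-1}\mathcal O^a$ be the outer part of the residual. Cancel it by
$$F=\int_t^{x/2}E^o\,dt',\qquad\text{or, for }\beta,\qquad F=U^{-1}\int_t^{x/2}UE^o\,dt' .$$
Then $\hat F=0$. In the coordinates $(x,\xi,y)$ these are integrals over $[0,\xi]$, and the class $\mathcal O^a$ is defined by the fields $\rho\partial_x$, $U\partial_\xi$, $\partial_y$. Since $\int_0^\xi d\xi'/U\le C|\log\varepsilon|$, we get $F\in\mathcal O^a$.

*Inner step.* What remains of the residual, modulo $\mathcal R^{a+1/2}$, is some $E^{in}\in U^{-1}\mathcal I^a$. We invert the inner form using
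$$\partial_\zeta^{-1}f=-\int_\zeta^\infty f,\qquad\mathcal A^{-1}f=\frac1{e^\zeta-1}\int_0^\zeta e^sf(s)\,ds .$$
Both operators preserve smoothness at $\zeta=0$ and bounds of the form $(1+\zeta)^Ce^{-\zeta}$ on all derivatives. After multiplying by $\chi$, we obtain a correction $F\in\mathcal I^{a+1/2}$.

It remains to maintain admissibility.

For $Q$, we also subtract the function $F(x,x/2,y)\in\mathcal O^{a+1/2}$. This restores $\hat Q=0$ and changes the residuals only by elements of $\mathcal R^{a+1/2}$.

For $p$, we already know that $E_Q\in\mathcal R^{a+1/2}$. So (3.3) gives $q\hat E^{in}\in\mathcal R^{a+1/2}$. Subtracting this term, we may assume $\hat E^{in}=0$. Then
$$F=\frac{\hat w}4\,\chi\,\mathcal A^{-1}\big(\omega\,\partial_\zeta^{-1}(\omega^{-1}E^{in})\big)$$
is smooth and vanishes on the axis.

After finitely many rounds the residuals lie in $\mathcal R^{40}$.

For the last assertion, we always take the outer part of an expression to be the result of deleting all inner terms, including $q$. The outer step takes place at fixed $(x,y)$. The inner step takes place at fixed $(t,y)$ inside the layer, whose width is $\lesssim w$. The assertion follows by induction. ∎

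### Geometry of $\bar g$

From now on, $0\le t\le1$ and $\bar g$ is the metric given by Proposition 3.1.

**Dependence on $y$.** By (W2) and the last assertion of the proposition, the functions $P,Q,\beta,v-v_0,v_x$ and all the scales are independent of $y$ near each waist. The same is true for $x\ge1$. Everywhere else $w\le1$, and by (W1) each derivative $e_3=e^{-v}\partial_y$ gains a factor $\lesssim\varepsilon^{40}$.

The function $v$ enters the frame connection and $\frac d{dt}\bar g$ only through $v_x$ and $v_t$, since adding a function of $y$ to $v$ is a reparametrization. Hatted quantities will be used only in the layer, where the same remarks apply to them.

Consequently, we may compute as though $\bar g$ and the scales did not depend on $y$. For a quantity involving $m\le10$ derivatives, a time derivative counting twice, the error is $\lesssim\varepsilon^{40}w^{-m/2}$. This is at most $\varepsilon^{30}\ell^{-m/2}$. We call such errors *negligible* and omit them from identities.

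By (3.1), $E$ and its first few derivatives are negligible. On $\{\zeta\le1\}$, these estimates are read in Cartesian coordinates on $\mathbb R^2$ scaled by $\hat w^{1/2}$. In those coordinates $\zeta$ is the squared radius, and (3.3) is the condition for (3.1) to be smooth.

**Curvature.** For $j\ge2$ we have $\nabla_{e_j}e_1=\kappa_je_j$, where
$$\kappa_2=\frac{P_x/2-PQ_x}{\sqrt P},\qquad\kappa_3=\sqrt P\,v_x\lesssim\frac{\sqrt w}\rho,\qquad\kappa_4=\kappa_5=\sqrt P\,\beta_x\lesssim\frac{\sqrt w}U .$$
The curvature operator is diagonal. Its entries are $K_{1j}=-e_1\kappa_j-\kappa_j^2$ and $K_{ij}=-\kappa_i\kappa_j$ for $2\le i<j\le5$, with $e^{-2\beta}$ added for $K_{45}$.

Since $\hat p=0$, we have $qp\in\mathcal I^1$. Therefore
$$K:=K_{12}=-\tfrac12P_{xx}+\tfrac32P_xQ_x+PQ_{xx}-PQ_x^2\ \in\ \frac{2q}{\hat w}+w^{-1}\mathcal I^1+U^{-1}\mathcal O^1 .\tag{3.6}$$
Modulo $\mathcal R^{1/2}$,
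$$K\equiv\frac{2q}{\hat w},\qquad\beta_x\equiv\frac1{2U},\qquad K_{14}\equiv K_{24}\equiv-\frac q{2U},\qquad K_{45}\equiv\frac1U,\tag{3.7}$$
while $K_{13},K_{23},K_{34},\kappa_3^2,\kappa_4^2\equiv0$. The index $5$ behaves like $4$.

Differentiating these formulas gives
$$|\nabla^m\mathrm{Rm}|\le C\ell^{-1-m/2}\quad(m\le4).\tag{3.8}$$
Since $P\le2w$ and $Z$ is bounded, we also have
$$|\nabla\ell|\le C\sqrt\ell,\qquad|\tfrac d{dt}\ell|+|\tfrac d{dt}\rho|\le C,\qquad|\nabla\log\rho|\le C\sqrt{\varepsilon/\rho}\le1 .\tag{3.9}$$

**Lemma 3.2.** *Every $\bar g(t)$, $0\le t\le1$, is complete.*

*Proof.* Along a curve of finite length, $z$ is bounded and $\log\rho$ has bounded variation. Hence $x$ is bounded. On $W_j$ we have $\rho\in[3x_j,7x_j]$, so the curve meets only finitely many waists. By (W1), $e^v$ is then bounded below along the curve, so $y$ is bounded. The curve therefore stays in a compact set. ∎

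## 4. The heat equation on the axis

Let $D=e^{-\hat v_0}\partial_y$.

**Lemma 4.1.** *The equation $\partial_t\psi=D^2\psi$ has a smooth solution $\psi_*:[0,1]\times\mathbb R\to[0,1]$ such that*
$$\psi_*(0,\cdot)=0,\qquad\lim_{y\to+\infty}\psi_*(t,y)=1\quad\text{for every }t>0 .$$
*On the axis it satisfies $D^m\psi_*\lesssim\hat\rho^{-m/2}$ for $m\le5$.*

*Proof.* Let $Y$ be the diffusion with generator $D^2$, run backwards in $t$. Its coefficients are bounded when $t$ is bounded away from $0$. The words "start" and "end" refer to the direction in which $Y$ runs.

Call the time interval $x_j\le2t\le10x_j$ the $j$-th *window*, and call $3x_j\le2t\le7x_j$ its *middle*. The $i$ windows with first index $i$ fill an interval $[s_{i+1},s_i]$, which we call a *block*. We claim that for large $i$,
$$\mathbb P\big(Y(s_{i+1})\ge i+1\ \big|\ Y(s_i)=y\big)\ge1-i^{-2}\qquad\text{for all }y\ge i.\tag{4.1}$$

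Write $d=1/(10i)$. Call window $j$ *exceptional* if either of the following happens during it.

* $Y$ crosses one of the two components of $I_j^2\setminus I_j^1$.
* Before or after the middle, $Y$ crosses $[y_j,y_j+d]$ or $[y_j+3-d,y_j+3]$.

On these intervals, at these times, the coefficients of $Y$ are $O(10^{-j})$ by (W1) and (W3). Apply Itô's formula and Doob's inequality to a smooth step function across each interval. This shows that the window is exceptional with probability at most $Cd^{-2}10^{-j}\le2^{-j}$.

Call window $j$ *successful* if $Y\ge y_j+3-d$ at its end. Within a block, $y_{j+1}=y_j-10d$. Hence, if $Y(s_i)\ge i$ and no window of the block is exceptional:

* $Y\ge y_j+d$ at the start of every window of the block;
* once a window is successful, so are all the later windows of the block.

Success in the last window implies $Y(s_{i+1})\ge i+1$.

Suppose $Y\ge y_j+d$ at the start of window $j$. We show that the window succeeds with probability at least $1/3$. Barring an exception, $Y\ge y_j$ at the start of the middle. A one-dimensional diffusion is monotone in its starting point, so we may suppose that $Y=y_j$ at that time.

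Use the coordinate $\int_{y_j}^ye^{\Lambda_j(1-\eta_j)}$. By (W2), during the middle and until it leaves $I_j^2$, the process is a Brownian motion with a deterministic clock. Leaving $I_j^2$ is exceptional. The times at which $\tilde\alpha=1$ contribute variance at least $c\,x_j(\delta x_j)^{-2}$, which tends to infinity with $j$. The point $y_j+3$ has coordinate $3$.

So the probability that $Y\ge y_j+3$ at the end of the middle tends to $1/2$. Barring an exception, the window is then successful.

The block therefore fails with probability at most $(2/3)^i+i2^{-i}$. This proves (4.1).

Let $\psi_m(t,y)=\mathbb P(Y(s_m)\ge m\mid Y(t)=y)$ for $t>s_m$, and let $\psi_m=0$ for $t\le s_m$. On any compact subset of $[0,1]\times\mathbb R$, this is a smooth solution once $m$ is large. A subsequence converges locally smoothly, up to $t=0$, to a solution $\psi_*$ with zero initial data.

By (4.1), for large $i$ with $s_i<t$,
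$$\psi_*(t,y)\ge\mathbb P\big(Y(s_i)\ge i\mid Y(t)=y\big)-\sum_{i'\ge i}(i')^{-2}.$$
Letting $y\to\infty$ and then $i\to\infty$ gives the stated limit.

Finally, $\partial_t\hat v_0\lesssim1/\hat\rho$, and the $D$-derivatives of this function are negligible. Fix a time and use arclength at that time as the coordinate. On parabolic cylinders of radius $\hat\rho^{1/2}|\log\hat\varepsilon|^{-C}$, the rescaled equation has uniformly controlled coefficients. Interior estimates, using the zero initial data when the cylinder reaches $t=0$, give the derivative bounds. ∎

## 5. The linearized flow

Let $D_t$ be the usual time derivative on tensors for which $D_t\bar g=0$. Put
$$\mathcal L=D_t-\Delta-2\mathring R,\qquad(\mathring Rh)_{ij}=R_{ikjl}h^{kl},$$
with the sign convention $\mathring R\bar g=\mathrm{Ric}$.

Let $\Pi=e_1^2+e_2^2$ and $\Pi_S=e_4^2+e_5^2$. Both tensors are smooth on $M$. Set
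$$\lambda=-\frac w{2U_0},\qquad H=\Pi+\lambda\Pi_S ,$$
so that $|\lambda|\asymp\varepsilon^{1/2}$. Every symmetric two-tensor decomposes as
$$F=F^\parallel H+F^\perp,\qquad F^\parallel=\tfrac12\langle F,\Pi\rangle,\qquad\langle F^\perp,\Pi\rangle=0 .$$
Write $|h|_1=|h|+\sqrt\ell\,|\nabla h|$, and define
$$V=2K-\sum_{j=3}^5\kappa_j^2+2\lambda\,(K_{14}+K_{24}+\kappa_4^2)\ \in\ \frac{4q}{\hat w}+\mathcal R^{1/2}.$$

**Lemma 5.1.** *Let $u$ be an invariant function, and let $k$ be a symmetric two-tensor with $\langle k,\Pi\rangle=0$. Then*
$$\begin{aligned}|\mathcal L(uH)^\parallel-(\Box-V)u|&\le\varepsilon^2\ell^{-1}|u|_1,&\qquad\mathcal L(uH)^\perp&\lesssim\rho^{-1}|u|_1,\\
(\mathcal Lk)^\parallel&\lesssim\varepsilon^{1/4}\ell^{-1}|k|_1,&2\langle\mathring Rk,k\rangle&\le17\,\ell^{-1}|k|^2 .\end{aligned}$$

*Proof.* Up to negligible terms, $D_t\Pi=D_t\Pi_S=0$. The only nonzero first derivatives are
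$$\nabla_{e_j}\Pi=\kappa_j(e_1\otimes e_j+e_j\otimes e_1)\quad(j=3,4,5),\qquad\nabla_{e_j}\Pi_S=-\nabla_{e_j}\Pi\quad(j=4,5).$$
Also,
$$\begin{gathered}\Delta\Pi=2\sum_{j=3}^5\kappa_j^2(e_j^2-e_1^2),\qquad\Delta\Pi_S=2\kappa_4^2(2e_1^2-\Pi_S),\\ \mathring R\Pi=K\Pi+\sum_{j=3}^5(K_{1j}+K_{2j})e_j^2 .\end{gathered}$$
The gradient of $u$ has no component along $S^2$. Hence
$$\mathcal L(uH)=(\Box u)H-2e_3(u)\nabla_{e_3}\Pi+\big(u\Box\lambda-2\langle\nabla u,\nabla\lambda\rangle\big)\Pi_S-u(\Delta+2\mathring R)\Pi-u\lambda(\Delta+2\mathring R)\Pi_S .$$
Pairing with $\Pi/2$ gives the first estimate.

Now subtract $(\Box u-Vu)H$. By (3.7), every remaining term is $\lesssim|u|_1/\rho$, except possibly
$$u\big(\lambda V-2K_{14}-2K_{24}\big)\Pi_S .$$
Modulo $\mathcal R^{1/2}$, the bracket equals $2q\big(U^{-1}-w/(\hat wU_0)\big)$. This is $\lesssim w/U_0^2\asymp1/\rho$, which proves the second estimate.

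Differentiating $\langle k,\Pi\rangle=0$ gives
$$(\mathcal Lk)^\parallel=\langle\nabla k,\nabla\Pi\rangle+\tfrac12\langle k,\Delta\Pi\rangle-\langle k,\mathring R\Pi-K\Pi\rangle .$$
The third estimate follows, since $\sqrt{w\ell}/U\lesssim\varepsilon^{1/4}$ and $q\ell/U\lesssim\varepsilon^{1/2}$.

Finally, $k$ is trace-free on the $(e_1,e_2)$-plane. So the part $2q/\hat w$ of $K$ contributes nonpositively to $\langle\mathring Rk,k\rangle$. All remaining entries of the curvature operator are at most $2/U\le2/\ell$ in absolute value. This gives the last estimate. ∎

### The unstable mode

The next computation is the heart of the construction. Let
$$\Psi=\tfrac12\chi\,\hat wK,\qquad\nu=\partial_t\log\hat\rho=2\,\widehat{\rho_x}/\hat\rho\asymp1/\hat\rho .$$
The function $\Psi$ is supported in the layer. By (3.6), it satisfies there
$$\Psi-q\lesssim\varepsilon,\qquad q/2-\varepsilon^{5/4}\le\Psi\le2q+\varepsilon^{5/4}.\tag{5.1}$$

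**Lemma 5.2.** *For each fixed real $b$,*
$$(\Box-V)(\hat\varepsilon^b\Psi)-(b-2)\,\nu\,\hat\varepsilon^b\Psi\lesssim\varepsilon^{b+1/2}/\rho .$$

*Proof.* Since $E$ is negligible, the evolution equation of the curvature tensor gives
$$\Box K=2K^2+2\sum_{j=3}^5\Big(K_{1j}K_{2j}+\kappa_j^2\,(K_{2j}-K)\Big).$$
The terms containing $\kappa_j^2$ are the difference $(\Delta\mathrm{Rm})_{1212}-\Delta K$.

Put $B=1/(2\hat U_0)$ and $\mu=2\hat wB^2$. The definition of $U_0$ gives $\mu=4\nu$. In the layer, (3.7) yields
$$K_{14}+qB,\ \ K_{24}+qB\lesssim\frac1\rho,\qquad\lambda+\hat wB\lesssim\varepsilon,\qquad\sum_{j=3}^5\kappa_j^2-\mu(1-q)\lesssim\frac{\varepsilon^{1/2}}\rho .$$
Therefore, up to errors $\lesssim\varepsilon^{1/2}/\rho$,
$$\begin{aligned}V&=2K-\mu(1-q)+2\mu q,\\ \hat w\,\Box K&=\big(2K-2\mu(1-q)+\mu q\big)\,\hat wK .\end{aligned}$$
The terms containing $q$ cancel on subtraction. With the same error,
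$$\hat w\,(\Box-V)K=-\mu\,\hat wK=-4\nu\,\hat wK .$$
For $t\le1$ we have $\hat\varepsilon=\delta\hat\rho$ and $\hat w=\delta\hat\rho^2$. Hence $\partial_t\log(\hat\varepsilon^b\hat w)=(b+2)\nu$. This proves the claim, apart from the terms containing derivatives of $\chi$.

Where $\chi$ is not locally constant, (3.6) shows that $\hat wK$ and $w\partial_x(\hat wK)$ are $\lesssim\varepsilon^{3/2}$. Those terms are therefore $\lesssim\varepsilon^{b+3/2}/w=\varepsilon^{b+1/2}/\rho$. ∎

### Barriers

From now on, let
$$b=2+\tfrac1{16},\qquad\phi=\varepsilon^b\,(w/\ell)^{20}.$$
Then $c\,\varepsilon^{23}\le\phi\le\varepsilon^b$.

Let $0\le s\le1$. We have $\partial_t(\varepsilon^s\phi)=40\,\varepsilon^s\phi/\ell$. We also have
$$|P\partial_x^2(\varepsilon^s\phi)|\le Cw\ell^{-2}\varepsilon^s\phi,$$
where $C$ does not depend on $A$ once $A\delta\le1$. Since $w/\ell\le1/A$, we can fix $A$ so large that
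$$\Box(\varepsilon^s\phi)\ge20\,\varepsilon^s\phi/\ell\qquad(0\le s\le1).\tag{5.2}$$

Put $\Theta=\hat\varepsilon^b\Psi+c_1\varepsilon\phi$, where $c_1>0$ is a small constant. We claim that
$$0<\Theta\le C\,\frac w\ell\,\phi,\qquad(\Box-V)\Theta\ge c_1\frac{\varepsilon\phi}\ell .\tag{5.3}$$
In the layer, $\varepsilon^b\lesssim\phi$ and $\varepsilon^b/\rho\lesssim\varepsilon\phi/\ell$. The first claim follows from this and (5.1), together with $q\le C(w/\ell)^{21}$ and $\varepsilon\le Cw/\ell$.

For the second claim, (5.2) gives
$$(\Box-V)(\varepsilon\phi)\ge19\,\varepsilon\phi/\ell-C\varepsilon^bq/\rho .$$
In the layer, Lemma 5.2 and (5.1) give
$$(\Box-V)(\hat\varepsilon^b\Psi)\ge c\,\varepsilon^bq/\rho-\varepsilon^{b+1/4}/\rho .$$
Choose $c_1$ so that the terms containing $q$ have a nonnegative sum. The remaining negative term is $o(1)\,\varepsilon\phi/\ell$. This proves (5.3).

### A right inverse

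At each point of $M\times[0,1]$, consider the backward parabolic cylinder of radius $c\sqrt\ell$, truncated at $t=0$. By (3.9), the functions $\ell,\rho,\varepsilon,w,\phi$ vary by bounded factors on it. Pull the cylinder back by the exponential map and rescale by $1/\ell$. By (3.8), the coefficients of $\mathcal L$ are then uniformly controlled.

Let $|\cdot|_{1/2}$ and $|\cdot|_{5/2}$ denote the parabolic Hölder norms of these orders on the rescaled cylinder. For $h$ vanishing at $t=0$, the standard interior estimates read
$$|h|_1\le C\sup\big(|h|+\ell|\mathcal Lh|\big),\qquad|h|_{5/2}\le C\sup\big(|h|+\ell|\mathcal Lh|_{1/2}\big),\tag{5.4}$$
with suprema over a slightly larger cylinder. The same estimates hold for $\Box-V$, since $V$ is controlled in the same way as the curvature.

Let $\mathbf X$ and $\mathbf Y$ be the Banach spaces of invariant symmetric two-tensors with the norms
$$\begin{aligned}\|h\|_{\mathbf X}&=\sup\ \phi^{-1}\big(|h|_{5/2}+\varepsilon^{-7/8}|h^\perp|\big),\\ \|F\|_{\mathbf Y}&=\sup\ \ell\phi^{-1}\big(|F|_{1/2}+\varepsilon^{-1}|F^\parallel|+\varepsilon^{-7/8}|F^\perp|\big).\end{aligned}$$
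Elements of $\mathbf X$ are required to vanish at $t=0$.

**Proposition 5.3.** *There is a linear map $\mathcal G:\mathbf Y\to\mathbf X$ with $\mathcal L\mathcal G=\mathrm{id}$, whose norm is bounded independently of $\delta$.*

*Proof.* Let $\|F\|_{\mathbf Y}\le1$. Multiply $F$ by a cutoff in time that vanishes for $t\le t_1$ and equals $1$ for $t\ge2t_1$. Call the result $F'$.

On $[t_1,1]$, the metrics are complete with bounded curvature, and $F'$ is bounded. So $\mathcal Lh=F'$ has a unique bounded solution vanishing for $t\le t_1$. This solution is invariant.

Write $h=uH+k$ with $k=h^\perp$, and set
$$M_1=\sup\frac{\ell\,|u|_1}{w\phi},\qquad M_2=\sup\frac{|k|_1}{\varepsilon^{7/8}\phi}.$$
These numbers are finite by (5.4), because $\varepsilon$ and $w/\ell$ are bounded below for $t\ge t_1$.

The two components of the equation are
$$\mathcal L(uH)^\parallel=F'^\parallel-(\mathcal Lk)^\parallel,\qquad\mathcal Lk=F'^\perp-\mathcal L(uH)^\perp+(\mathcal Lk)^\parallel H .$$
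By Lemma 5.1,
$$(\mathcal Lk)^\parallel\lesssim M_2\,\varepsilon^{9/8}\phi/\ell,\qquad\mathcal L(uH)^\perp\lesssim M_1\,\varepsilon\phi/\ell .$$
Hence, with $\Gamma=1+o(1)(M_1+M_2)$,
$$|(\Box-V)u|\le\Gamma\,\varepsilon\phi/\ell,\qquad|\mathcal Lk|\le\Gamma\,\varepsilon^{7/8}\phi/\ell .$$
Where $k\ne0$, Kato's inequality gives $\Box|k|\le17|k|/\ell+|\mathcal Lk|$.

Apply the maximum principle for bounded functions on $M\times[t_1,1]$, with the barriers (5.3) and (5.2). It gives
$$|u|\le\Gamma\Theta/c_1\le C\Gamma\,\frac w\ell\,\phi,\qquad|k|\le\Gamma\varepsilon^{7/8}\phi .$$
Applying (5.4) to $u$ and $k$ separately, we obtain $M_1+M_2\le C\Gamma$. For small $\delta$, it follows that $M_1+M_2\le C$, uniformly in $t_1$.

Take $t_1=1/m$ with $m\to\infty$. The corresponding solutions are locally equicontinuous up to $t=0$. Define $\mathcal GF$ as their locally uniform limit along a fixed free ultrafilter. This makes $\mathcal G$ linear.

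The limit solves $\mathcal Lh=F$, vanishes at $t=0$, and satisfies the same pointwise bounds. The Schauder estimate in (5.4) completes the proof. ∎

## 6. Proof of Theorem A

Let $\psi$ be one of the functions
$$\sigma\psi_*\quad(0\le\sigma\le1),\qquad\text{or, if }n\ge6,\qquad\psi_*\,e^{-t}\cos z_1 .$$
Each solves $\partial_t\psi=D^2\psi+\Delta_z\psi$ and vanishes at $t=0$. Put
$$h_1=\psi\,\hat\varepsilon^2\,\Psi H .$$

**Step 1: $h_1$ almost solves the linear equation.** The tensor $h_1$ is supported in the layer. There $v-\hat v_0\lesssim\varepsilon^{1/2}$. So, up to negligible terms,
$$\Box\psi=\big(1-e^{-2(v-\hat v_0)}\big)D^2\psi\lesssim\varepsilon^{1/2}/\rho .$$
The cross term $\langle\nabla\psi,\nabla(\hat\varepsilon^2\Psi)\rangle$ is negligible, since $\nabla\psi$ has only $y$ and $z$ components.

Lemma 5.1, and Lemma 5.2 with exponent $2$, now give
$$\ell\,(\mathcal Lh_1)^\parallel\lesssim\varepsilon^{7/2},\qquad\ell\,(\mathcal Lh_1)^\perp\lesssim\varepsilon^3 .$$
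The rescaled derivatives of $h_1$ up to parabolic order four are $\lesssim\varepsilon^2$. By interpolation, $\ell|\mathcal Lh_1|_{1/2}\lesssim\varepsilon^{5/2}$.

In the layer $\varepsilon^b\lesssim\phi$. Since $b<\min\{\frac52,\ \frac72-1,\ 3-\frac78\}$, we conclude that
$$\|\mathcal Lh_1\|_{\mathbf Y}=o(1),\qquad|h_1|_{5/2}\le\tfrac12\varepsilon^{-1/8}\phi .$$

**Step 2: the nonlinear equation.** Consider the Ricci–DeTurck equation for $\tilde g=\bar g+h$:
$$\tfrac d{dt}\tilde g=-2\,\mathrm{Ric}(\tilde g)+\mathrm{Lie}_X\tilde g,\qquad X^k=\tilde g^{ij}(\tilde\Gamma_{ij}^k-\bar\Gamma_{ij}^k).$$
It is equivalent to
$$\mathcal Lh=-E+E*h+\mathcal Q(h),\qquad\mathcal Q(h)=h*\nabla^2h+\nabla h*\nabla h+\mathrm{Rm}*h*h ,$$
where the coefficients of the contractions are smooth functions of $h$. We seek $h=h_1+h_2$ with
$$h_2=\mathcal G\big(-\mathcal Lh_1-E+E*h+\mathcal Q(h)\big).\tag{6.1}$$

If $\|h_2\|_{\mathbf X}\le1$, then $|h|_{5/2}\le\varepsilon^{-1/8}\phi\le\varepsilon^{15/8}$. For two such tensors $h,h'$,
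$$\ell|\mathcal Q(h)|_{1/2}\le C\varepsilon^{7/4}\phi,\qquad\ell|\mathcal Q(h)-\mathcal Q(h')|_{1/2}\le C\varepsilon^{15/8}\phi\,\|h-h'\|_{\mathbf X}.$$
Also $\ell|E|_{1/2}\le C\varepsilon^{30}\le C\varepsilon^7\phi$. Each of these bounds has a positive power of $\varepsilon$ to spare over the factor $\varepsilon\phi$ required in $\mathbf Y$.

For small $\delta$, the right side of (6.1) is therefore a contraction of the unit ball of $\mathbf X$. Let $h_2$ be its fixed point.

By parabolic regularity, $\tilde g$ is smooth on $M\times[0,1]$. Its initial value is $\bar g(0)$, which does not depend on $\psi$ and has the form $g_0\oplus dz^2$. By Lemma 3.2, every $\tilde g(t)$ is complete. By (3.8),
$$|\mathrm{Rm}(\tilde g)|\le C/\ell\le C/w\le C/(\delta t^2).\tag{6.2}$$

**Step 3: removing the DeTurck term.** We have
$$|X|\le C\varepsilon^{15/8}w^{-1/2},\qquad|\nabla x|\le C\sqrt w,\qquad|\nabla y|=e^{-v}\le C/\varepsilon .$$
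Since $\rho\ge2t$, every trajectory of $-X$ satisfies
$$|\dot x|\le C,\qquad|\dot y|+|\dot z|\le C\delta^{3/8}t^{-1/2}.$$
Thus no trajectory escapes to infinity, in either direction of time. So $-X$ generates equivariant diffeomorphisms $\Phi_t$ of $M$, $0\le t\le1$, with $\Phi_0=\mathrm{id}$. They preserve the axis and change $y$ and $z$ by $o(1)$.

Then $g(t)=\Phi_t^*\tilde g(t)$ is a complete Ricci flow. It starts from $\bar g(0)$ and satisfies (6.2).

**Step 4: distinguishing the flows.** On the axis,
$$\Psi-1\lesssim\varepsilon,\qquad|h_2^\parallel|\le C\varepsilon^b,\qquad|h_2^\perp|\le\varepsilon^{b+7/8},\qquad|\lambda|\asymp\varepsilon^{1/2}.$$
Hence the $O(3)$-orbit through a point of the axis has $\tilde g(t)$-area
$$4\pi e^{2\hat\beta}\Big(1+\hat\lambda\,\hat\varepsilon^2\big(\psi+O(\hat\varepsilon^{1/16})\big)\Big).\tag{6.3}$$
Fix $t>0$ and let $y$ be large. Then $\hat\varepsilon=2\delta t$. By the last assertion of Proposition 3.1, $\hat\beta$ and $\hat\lambda\ne0$ do not depend on $y$. By Lemma 4.1, $\psi_*\to1$ as $y\to+\infty$.

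Take $\psi=\sigma\psi_*$. By (6.3) and Step 3, the $g(t)$-areas of these orbits as $y\to+\infty$ determine $\sigma$ up to $O((\delta t)^{1/16})$. Letting $t\to0$, we see that the flow determines $\sigma$. This proves (1).

Take $\psi=\psi_*e^{-t}\cos z_1$. For small $\delta$, any $t\in(0,1]$ and large $y$, the orbits over $z_1=0$ and $z_1=\pi$ have different $g(t)$-areas. This is impossible for a product metric, which proves (2).

Finally, replacing $g(t)$ by $Tg(t/T)$ multiplies the constant in (6.2) by $T$. We choose $T$ so that this constant is at most $c_*$. ∎

## 7. Proof of Theorem B

The notation of this section is independent of Sections 2–6. We use PDE–ODE systems of the kind introduced by Kotschwar [K1, K3] and used by Cook [Co]. The new ingredient is a barrier showing that a disturbance from infinity travels with speed at most of order $\sqrt{\mathcal K}$. Constants depend only on the dimension and on the types of the tensors involved.

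**A time scale.** Put
$$\tau_0(t)=\min\{t,\ 1/\mathcal K(t/2)\},\qquad\tau(t)=\frac1t\int_0^t\tau_0 .$$
Then $\tau_0(t/2)/2\le\tau(t)\le\tau_0(t)$ and $0\le\tau'\le1$. In particular, $I=\int_0^T\tau^{-1/2}dt$ is finite. Shi's estimates [S] give $|\nabla^m\mathrm{Rm}|\le C\tau^{-1-m/2}$ for $m\le4$.

Let $d_t$ be the $g(t)$-distance from a fixed point. We use the standard distance distortion estimate [P, Lemma 8.3]: if $|\mathrm{Rm}|\le\lambda^2$ along a minimizing geodesic, then the time derivative of its length is at least $-C\lambda$.

It gives $d_t\ge d_0-CI$. So for every $R$, the set $\Omega=\{d_t\le2R\}$ is compact in $M\times[0,T]$.

By smoothness on $\Omega$, we can choose $\eta=\eta(R)\in(0,1]$ so small that $\lambda=(\tau+\eta)^{-1/2}$ satisfies
$$|\nabla^m\mathrm{Rm}|\le C\lambda^{2+m}\quad\text{on }\Omega\qquad(m\le4),$$
for each flow under consideration, with $C$ independent of $R$. Indeed, Shi's estimates apply where $\tau\ge\eta$, and compactness applies where $\tau\le\eta$. Note that $-\lambda^3/2\le\lambda'\le0$.

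**The systems.** In each case we define tensors $X,Y$ that vanish at $t=0$. At all points of $\Omega$ where $|Y|\le c_0$, for a small constant $c_0$, they satisfy
$$\begin{gathered}|X|+\lambda^{-1}|\nabla X|\le C,\qquad|(D_t-\Delta)X|\le C\lambda^2\big(|X|+|Y|\big),\\ |D_tY|\le C\lambda^2\big(|X|+\lambda^{-1}|\nabla X|+|Y|\big).\end{gathered}\tag{7.1}$$
Here $D_t$ is the time derivative with $D_tg=0$.

For (1), let $g,\tilde g$ be the two flows. Put $h=g-\tilde g$, $A=\nabla-\tilde\nabla$ and $T_m=\nabla^m\mathrm{Rm}-\tilde\nabla^m\widetilde{\mathrm{Rm}}$. Set
$$X=(\lambda^{-2}T_0,\ \lambda^{-3}T_1),\qquad Y=(h,\ \lambda^{-1}A,\ \lambda^{-2}\nabla A).$$
Suppressing traces and bounded metric factors, we have, as in [K1],
$$\begin{gathered}\partial_th=T_0,\qquad\nabla h=A,\qquad\partial_tA=T_1+h*\tilde\nabla\widetilde{\mathrm{Rm}},\\ (\Delta-\tilde\Delta)S=h*\tilde\nabla^2S+A*\tilde\nabla S+(\nabla A+A*A)*S\end{gathered}$$
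for any tensor $S$. Subtract the evolution equations of $\mathrm{Rm}$ and $\nabla\mathrm{Rm}$ for the two flows, and differentiate the equation for $A$. This gives (7.1).

For (2), extend the given parallel tensor by $D_tS=0$, and normalize so that $|S|=1$. Regard $\mathrm{Rm}$ as a two-form with values in skew endomorphisms, which act on tensors as derivations. Set
$$X=(\lambda^{-2}\,\mathrm{Rm}\cdot S,\ \lambda^{-3}\,\nabla\mathrm{Rm}\cdot S),\qquad Y=(\lambda^{-1}\nabla S,\ \lambda^{-2}\nabla^2S).$$
Each term of $(D_t-\Delta)\nabla^m\mathrm{Rm}$, for $m=0,1$, has two curvature factors. Its endomorphism part is either that of one factor or the commutator of those of both. Consequently,
$$\big|\big((D_t-\Delta)\nabla^m\mathrm{Rm}\big)\cdot S\big|\le C\sum_{i+j=m}|\nabla^i\mathrm{Rm}|\,|\nabla^j\mathrm{Rm}\cdot S| .$$
Derivatives falling on $S$ produce components of $Y$. Moreover,
$$D_t\nabla S=\pm(\operatorname{div}\mathrm{Rm})\cdot S+\mathrm{Ric}*\nabla S .$$
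Differentiating this identity once more gives (7.1).

**The barrier.** Let $B$ be a large constant, and let $R>BI$. Define
$$r(t)=R-B\int_0^t\lambda,\qquad\mathcal D=\{d_t\le r(t)\},\qquad\Theta=e^{-\lambda r}\cosh(\lambda d_t).$$
On $\Omega$ we have $\partial_td_t\ge-C\lambda$ and $\Delta d_t\le C(\lambda+1/d_t)$, in the barrier sense. For large $B$, it follows that $(p,t)\in\mathcal D$ implies $(p,s)\in\mathcal D$ for all $s\le t$.

Since $\lambda'\le0$, on $\mathcal D$ we have
$$\partial_t\log\Theta=\lambda'\big(d_t\tanh(\lambda d_t)-r\big)+\lambda\big(B\lambda+\tanh(\lambda d_t)\,\partial_td_t\big)\ge(B-C)\lambda^2 .$$
Also $\Delta\Theta\le C\lambda^2\Theta$. Thus both $\partial_t\Theta$ and $(\partial_t-\Delta)\Theta$ are at least $\frac B2\lambda^2\Theta$. Finally, $\Theta\le1$ on $\mathcal D$, and $\Theta\ge1/6$ on the collar $\{r-1/\lambda\le d_t\le r\}$.

Suppose that $|Y|\le c_0$ on the compact set $\mathcal D\cap\{t\le t^*\}$. Let $N$ be the maximum on this set of
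$$\big(|X|+\lambda^{-1}|\nabla X|+|Y|\big)/\Theta .$$
Integrating the last inequality of (7.1) in time gives
$$|Y|\le(CN/B)\,\Theta .$$
On the lateral boundary, $|X|\le C\Theta$. The maximum principle therefore gives
$$|X|\le(C+CN/B)\,\Theta .$$

The same bound holds for $\lambda^{-1}|\nabla X|$. In the collar it follows from the first inequality of (7.1). At any other point, the backward cylinder of radius $c/\lambda$, truncated at $t=0$, lies in $\mathcal D$. On this cylinder, $\lambda$ is comparable to its central value and $\Theta$ is at most $C$ times its central value. So the interior gradient estimate applies.

Thus $N\le C+CN/B$. Fix $B$ large, independently of $R$. Then $N\le2C$, and
$$|Y|\le\tfrac12c_0\,\Theta .$$
This improves the assumption $|Y|\le c_0$. By continuity in $t^*$, it holds on all of $\mathcal D$.

Fix a point $p$ and a time $t>0$. For large $R$ we obtain
$$|Y|(p,t)\le\exp\Big(-\lambda(t)\big(R-BI-d_t(p)\big)\Big).$$
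As $R\to\infty$, $\lambda(t)$ stays between $(\tau(t)+1)^{-1/2}$ and $\tau(t)^{-1/2}$. Hence $g=\tilde g$ in case (1), and $\nabla S=0$ in case (2).

Finally, let $S(0)$ be the projection onto a factor of a product, or a Kähler complex structure. Since $D_tS=0$ and $D_tg=0$, the tensor $S$ remains an orthogonal projection or an orthogonal complex structure. Being parallel, it commutes with $\mathrm{Ric}$. The equation $D_tS=0$ then reduces to $\partial_tS=0$. So the original splitting, or the original complex structure, is parallel for every $g(t)$. ∎
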